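\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dsep}{d_{\mathrm{sep}}}
\newcommand{\mix}{t_{\mathrm{mix}}}
\newcommand{\tsep}{t_{\mathrm{sep}}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Alt}{\mathrm{Alt}}
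\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Cutoffs on cubic Cayley graphs]{Total variation and separation cutoffs are not equivalent on cubic Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence of Markov chains has cutoff in a given distance if that distance to equilibrium falls from near $1$ to near $0$ within a negligible fraction of the mixing time. Hermon, Lacoin and Peres showed that neither of total-variation cutoff and separation cutoff implies the other for lazy simple random walk on graphs of maximal degree at most $7$. Their graphs are highly inhomogeneous. We prove that both implications fail already on $3$-regular Cayley graphs, and that they fail by the largest possible margin. We also construct $3$-regular Cayley graphs which satisfy the product condition and have no pre-cutoff. This settles in the negative a question of Ding, Lubetzky and Peres, and a question of Hermon and Peres, about vertex-transitive graphs of bounded degree.
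\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be the transition matrix of an irreducible reversible Markov chain on a finite set, with equilibrium measure $\pi$. We always take the chain to be lazy, that is, $P(x,x)\ge 1/2$ for all $x$. Its \emph{\textbf{total-variation}} and \emph{\textbf{separation distances}} to equilibrium at time $t$ are
\[
d(t):=\max_x\sum_y\big(\pi(y)-P^t(x,y)\big)_+,\qquad \dsep(t):=1-\min_{x,y}\frac{P^t(x,y)}{\pi(y)}.
\]
Non-integer times are rounded down. Both functions are non-increasing, and $d\le\dsep$. We write $\mix(\eps)$ and $\tsep(\eps)$ for the first times at which they are at most $\eps$, and $\mix:=\mix(1/4)$. The \emph{\textbf{relaxation time}} is $\rel:=(1-\lambda_2)^{-1}$, where $\lambda_2$ is the second largest eigenvalue of $P$.

For a sequence of chains, the total-variation \emph{\textbf{pre-cutoff ratio}} is
\[
\sup_{0<\eps<1/2}\ \limsup_{n\to\infty}\ \mix^{(n)}(\eps)/\mix^{(n)}(1-\eps).
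\]
The sequence has \emph{\textbf{pre-cutoff}} if this ratio is finite and \emph{\textbf{cutoff}} if it equals $1$. The same notions for separation are defined with $\tsep$. When the mixing times diverge, pre-cutoff in either distance forces the \emph{\textbf{product condition}} $\rel^{(n)}=o(\mix^{(n)})$. We refer to \cite[Chapter 18]{LPW} for background.

For birth and death chains, total-variation cutoff, separation cutoff and the product condition are all equivalent \cite{DSC06,DLP}. Ding, Lubetzky and Peres closed their paper with two questions on how far this extends. The first \cite[Question 5.1]{DLP} asks whether the two cutoffs are equivalent for all lazy reversible chains. They are not.

\begin{atheorem}[Hermon, Lacoin and Peres \cite{HLP}]\label{thm:A}
For lazy simple random walks on graphs of maximal degree at most $7$, total-variation cutoff does not imply separation cutoff, and separation cutoff does not imply total-variation cutoff.
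\end{atheorem}

The graphs of \cite{HLP} have a center, which carries a fixed proportion of the mass, and two remote vertices from which it is hardest to reach. The proofs compare hitting times of the center. Nothing of this kind is available when all vertices look alike.

The second question \cite[Question 5.2]{DLP} concerns exactly that situation. It asks whether the product condition characterizes total-variation cutoff for lazy simple random walks on vertex-transitive graphs of bounded degree. Hermon and Peres \cite[\S 1.4]{HP} asked whether, on such graphs, it implies at least pre-cutoff. The closest counter-examples known to us give up either transitivity or the bound on the degree.

\begin{atheorem}\label{thm:B}\leavevmode
\begin{itemize}
\item[(i)] {\rm(Hermon and Peres \cite{HP})} There are graphs of bounded degree on which lazy simple random walk satisfies the product condition and has no pre-cutoff.
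\item[(ii)] {\rm(Blachar, Hermon and Salez \cite{BHS})} For continuous-time simple random walk on Cayley graphs of abelian groups $G$ with degree $O(\log|G|)$, the product condition is equivalent to total-variation cutoff. The equivalence can fail when the ratio of the degree to $\log|G|$ diverges, however slowly.
\end{itemize}
\end{atheorem}

The equivalence also holds for nilpotent groups under a condition on the degree \cite{HHS}.

In this note we show that transitivity and bounded degree together restore neither equivalence. Let $G$ be a finite group generated by an element $a$ of order at least $3$ and an involution $b$. Joining each $g\in G$ to $ga$, $ga^{-1}$ and $gb$ gives a connected, $3$-regular, vertex-transitive graph, which we call a \emph{\textbf{cubic Cayley graph}}. Lazy simple random walk on it holds with probability $1/2$ and uses each of $a,a^{-1},b$ with probability $1/6$. Its equilibrium measure is uniform, and we may always start it at the identity.

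\begin{theorem}\label{thm:main}
Within the class of lazy simple random walks on cubic Cayley graphs:
\begin{itemize}
\item[(i)] Total-variation cutoff does not imply separation cutoff, and separation cutoff does not imply total-variation cutoff.
\item[(ii)] The product condition does not imply pre-cutoff in either distance.
\end{itemize}
\end{theorem}

We give three examples and find the limits of both distances in each. Let $W$ be a standard Brownian motion and set, for $s>0$,
\begin{equation}\label{eq:profiles}
\rho(s):=\bbP\Big[\max_{[0,s]}W-\min_{[0,s]}W<1\Big],\qquad
\psi(s):=1-\inf_{z\in\C}\bbE\exp\Re\big(ze^{-iW_{2s}}\big).
\end{equation}
The function $\rho$ takes values in $(0,1)$ and decreases from $1$ to $0$. It is continuous, because the range of Brownian motion has a density \cite{Feller}. The function $\psi$ also takes values in $(0,1)$, see Lemma \ref{lem:torus}.

\begin{theorem}\label{thm:profiles}
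There are three sequences of cubic Cayley graphs, each with a time scale $T\to\infty$, along which $\big(d(sT),\dsep(sT)\big)$ has the following limits.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|ccc}
 & 0<s<1/2 & 1/2<s<1 & s>1\\ \hline
\text{Example \ref{ex:1}} & (1,1) & (0,\psi(s)) & (0,0)\\
\text{Example \ref{ex:2}} & (\rho(s),\rho(s)) & (\rho(s),\rho(s)) & (\rho(s),\rho(s))\\
\text{Example \ref{ex:3}} & (1,1) & (\rho(s),1) & (0,0)
\end{array}
\]
In Example \ref{ex:2} one has moreover $\rel=o(T)$.
\end{theorem}

Theorem \ref{thm:main} follows. Example \ref{ex:1} has total-variation cutoff at $T/2$ and pre-cutoff ratio $2$ in separation. Example \ref{ex:3} has separation cutoff at $T$ and pre-cutoff ratio $2$ in total-variation. In Example \ref{ex:2}, $\mix$ is of order $T$, so the product condition holds. But if $s_1<s_2$ and $\eps<\min(1-\rho(s_1),\rho(s_2))$, then eventually $\mix(1-\eps)\le s_1T$ and $\mix(\eps)\ge s_2T$. The same is true of $\tsep$, so both pre-cutoff ratios are infinite.

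\begin{remark}
The degree and the ratio are both optimal. A connected graph of maximal degree $2$ is a path or a cycle, and on these the product condition fails. When the mixing times diverge, cutoff in one distance bounds the pre-cutoff ratio in the other by $2$ \cite[\S 1]{HLP}. In \cite{HLP} the value $2$ is attained by weighted chains, but not by the simple random walks of Theorem \ref{thm:A}.
\end{remark}

\begin{remark}
The graphs which prove Theorem \ref{thm:A} are expanders, and ours are not, since each of them projects onto a long cycle. In particular we do not decide Peres' conjecture that transitive expanders have cutoff. Nor do we address the question on trees raised in \cite{HLP}.
\end{remark}

\subsection{Organization of the note}
The ideas behind the examples, and their sources, are explained informally in \S\ref{sec:overview}. In \S\ref{sec:pre} we introduce cubic Cayley graphs which approximate flat tori, and \S\ref{sec:ex1} derives Example \ref{ex:1} from them. The main construction, a lamplighter group, occupies \S\ref{sec:lamp} and gives Example \ref{ex:2}. The two constructions are combined in \S\ref{sec:ex3} to give Example \ref{ex:3}. Two technical proofs are placed in the appendix.

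\section{An overview of the constructions}\label{sec:overview}

\subsection{A basic process with two different cutoff times}
Run $n$ independent Brownian motions on the circle, at a speed such that the first Fourier coefficient of each equals $n^{-s}$ at time $s$. For $s>1/2$ their joint density at $(x_1,\dots,x_n)$ is close to $\exp\Re Z$, where $Z=2n^{-s}\sum_je^{ix_j}$. Total-variation sees typical points, where $Z$ is small once $s>1/2$. Separation sees the worst point, where $Z$ is large and negative until $s=1$. So there are two cutoffs, at times $1/2$ and $1$, as on the hypercube \cite[Chapter 18]{LPW}.

\subsection{Destroying the separation cutoff}
Rotate all $n$ coordinates by one more Brownian motion, which moves by a distance of order one in unit time. Typical points are not affected. The density becomes $\bbE\exp\Re(Ze^{-iW_{2s}})$, and now a large value of $Z$, in any direction, makes the density large. Its minimum stays strictly between $0$ and $1$ throughout $1/2<s<1$.

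\subsection{Destroying the total-variation cutoff}
Place a lamp, with values in a finite group $H$, at each site of a cycle of length $4\ell$. Four lamplighters stand at spacing $\ell$ and move together. Each multiplies the lamps it meets by elements of its own subgroup $H_w$, $w\in\Z_4$. A lamp is met by a new lamplighter about every $3\ell^2$ steps, and each such visit multiplies it by an almost uniform element of the corresponding subgroup.

We choose the subgroups, depending on a parameter $k$, so that a single lamp is close to uniform after $O(k)$ visits. This makes the relaxation time $o(k^2\ell^2)$. However, a product of uniform elements of the subgroups is \emph{exactly} uniform only once the lamplighters have wound about $k/4$ times around the cycle. Until then every lamp has a small bias, which can be detected if there are enough lamps. The walk therefore mixes when the range of the lamplighters' displacement, counted in $\Z$, reaches $k\ell$. This time is of order $k^2\ell^2$ and is not concentrated.

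The bias shrinks by a factor $k$ at each visit. By tuning $\ell$ we can thus force mixing to be complete at a deterministic time $T$ of the same order. Adding the basic process, with its separation cutoff at $T$, then hides the non-concentrated transition from separation but not from total-variation.

\subsection{Related constructions}
Preventing cutoff by making a chain mix at a non-concentrated random time goes back to the examples of Aldous and of Pak (see \cite[Chapter 18]{LPW}), and the idea is used in \cite{HLP,HP,BHS}. The link between the mixing of lamplighter chains and covering is due to H\"aggstr\"om and Jonasson \cite{HJ} and Peres and Revelle \cite{PR}. The ordinary lamplighter chain on a cycle has no cutoff, but it violates the product condition. The subgroups $H_w$ are what separates the two time scales here. Walks on abelian groups are compared with Brownian motion on flat tori in \cite{HHS}. To get by with two generators, we store many group elements at well-spaced sites of a wreath product and recover them by commutators. This is the embedding technique of B.~H.~Neumann and H.~Neumann \cite{NN}.

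\section{Preliminaries}\label{sec:pre}

Fix $n\ge3$. For $\kappa\in\{0,1\}$ and $s>0$, define on the torus $(\R/2\pi\Z)^n$, equipped with its normalized Lebesgue measure,
\begin{equation}\label{eq:h}
h^\kappa_{n,s}(x):=\sum_{z\in\Z^n}n^{-s|z|^2}e^{-\kappa s(z\cdot\one)^2}e^{iz\cdot x}=\bbE\prod_{j=1}^n\chi(x_j-\kappa W_{2s}).
\end{equation}
Here $\one=(1,\dots,1)$, and $\chi(x):=\sum_{j\in\Z}n^{-sj^2}e^{ijx}$ is the density of a centered Gaussian variable modulo $2\pi$. Set
\[
\tv^\kappa_n(s):=\int(1-h^\kappa_{n,s})_+,\qquad \sep^\kappa_n(s):=1-\min h^\kappa_{n,s}.
\]

These densities arise as limits of walks on cubic Cayley graphs. Let $\Gamma:=\Z^n\rtimes\Sym(n)$, with $(y,\sigma)(y',\sigma')=(y+\sigma y',\sigma\sigma')$ and $\sigma e_j=e_{\sigma(j)}$, and put
\[
a_0:=\big(e_1,(1\,2\cdots n)\big),\qquad b_0:=\big(0,(1\,2)\big).
\]
For $0\le j\le n-2$ we have $a_0^jb_0a_0^{-j}=(0,(j+1\ \,j+2))$. Hence $a_0$ and $b_0$ generate $\Sym(n)$, and then all of $\Gamma$. The element $a_0^n=(\one,\id)$ is central. The map $\theta(y,\sigma):=y\cdot\one$ is a homomorphism to $\Z$, with $\theta(a_0)=1$ and $\theta(b_0)=0$.

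Given positive multiples $M_0,M_1$ of $n$, let
\[
A:=M_1I+\frac{M_0-M_1}{n}\one\one^{\mathsf T},\qquad Q=Q(n,M_0,M_1):=(\Z^n/A\Z^n)\rtimes\Sym(n).
\]
The integer matrix $A$ commutes with permutations, and acts as $M_0$ on $\one$ and as $M_1$ on $\one^\perp$. On the finite group $Q$, the homomorphism $\theta$ is defined modulo $M_0$. The images of $a_0,b_0$ define a cubic Cayley graph of $Q$. We denote the lazy simple random walk on it by $(Y_t)$, and its distances to equilibrium by $d^Q$ and $\dsep^Q$. The following local limit theorem is proved in \S\ref{app:llt}.

\begin{proposition}\label{prop:llt}
For each $n\ge3$ there are $\alpha_0,\alpha_1>0$ with the following properties. Let $T,M_0,M_1\to\infty$ and $t/T\to s\in(0,\infty)$.
\begin{itemize}
\item[(i)] If $\alpha_0T/M_0^2\to\log n+\kappa n$ and $\alpha_1T/M_1^2\to\log n$, then
\[
d^Q(t)\to\tv^\kappa_n(s),\qquad \dsep^Q(t)\to\sep^\kappa_n(s),\qquad |Q|\max_q\bbP[Y_t=q]=O(1).
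\]
\item[(ii)] If $T/M_0^2\to\infty$ and $T/M_1^2\to\infty$, then $\dsep^Q(t)\to0$.
\end{itemize}
\end{proposition}

We shall also use the classical diameter bound on the spectral gap (see \cite{DSC93}), in the following form.

\begin{lemma}\label{lem:diam}
Let $\Sigma\ni1$ be a symmetric generating set of a finite group $H$, with diameter $\Delta$. Let $g$ be a product of $j$ independent uniform elements of $\Sigma$, interlaced with any deterministic elements of $H$. Then
\[
|H|\,\bbP[g=g']\ge1-|H|\exp\big(-j/(|\Sigma|\Delta^2)\big)\quad\text{for all }g'\in H.
\]
\end{lemma}

\begin{proof}
For a function $F$ on $H$ and $x\in H$, the triangle inequality gives $\|F(\cdot\,x)-F\|_2^2\le\Delta^2\sum_{\omega\in\Sigma}\|F(\cdot\,\omega)-F\|_2^2$. Averaging over $x$ shows that the walk driven by $\Sigma$ has spectral gap at least $1/(|\Sigma|\Delta^2)$. Its least eigenvalue is at least $-1+2/|\Sigma|$, since $1\in\Sigma$. So each random factor contracts the $\ell^2$ distance between the law and the uniform law by a factor at most $1-1/(|\Sigma|\Delta^2)$. Deterministic factors preserve this distance, which is initially at most $1$.
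\end{proof}

\section{An example with total-variation cutoff and no separation cutoff}\label{sec:ex1}

\begin{lemma}\label{lem:torus}
Let $\kappa\in\{0,1\}$. As $n\to\infty$,
\[
\tv^\kappa_n(s)\to\begin{cases}1&\text{if }s<1/2,\\0&\text{if }s>1/2,\end{cases}
\qquad
\sep^\kappa_n(s)\to\begin{cases}1&\text{if }s<1/2,\\ 1&\text{if }1/2<s<1,\ \kappa=0,\\ \psi(s)&\text{if }1/2<s<1,\ \kappa=1,\\0&\text{if }s>1.\end{cases}
\]
Moreover $0<\psi(s)<1$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $U(x):=\sum_je^{ix_j}$, so that $\int|U|^2=n$. Suppose that $x$ has density $h^\kappa_{n,s}$. Given $W_{2s}$, the terms of $U$ are independent, and have a common mean of modulus $n^{-s}$. If $s<1/2$, Chebyshev's inequality shows that $\{|U|\ge n^{1-s}/2\}$ has probability tending to $1$, while its Lebesgue measure tends to $0$. Both distances therefore tend to $1$.

Let $s>1/2$. Since $\log\chi(x)=2n^{-s}\cos x+O(n^{-2s})$, we have, uniformly in $x$,
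\[
h^\kappa_{n,s}(x)=(1+o(1))\,\Phi\big(2n^{-s}U(x)\big),\qquad\Phi(z):=\bbE\exp\Re\big(ze^{-i\kappa W_{2s}}\big).
\]
The function $\Phi$ is continuous, it does not depend on $n$, and $\Phi(0)=1$. As $n^{-s}U\to0$ in Lebesgue measure, $\tv^\kappa_n(s)\to0$. The image of $2n^{-s}U$ is the disc of radius $2n^{1-s}$ centered at $0$. Hence $\min h^\kappa_{n,s}$ tends to $1$ if $s>1$, and to $\inf\Phi$ if $s<1$. This infimum is $0$ for $\kappa=0$ and $1-\psi(s)$ for $\kappa=1$.

Finally let $\kappa=1$. Then $\Phi(z)\ge\bbP[\Re(ze^{-iW_{2s}})\ge0]$. This is bounded away from $0$ uniformly in $z$, because $W_{2s}$ modulo $2\pi$ has a positive continuous density. So $\psi(s)<1$. For small $r>0$ we have $\Phi(-r)=1-re^{-s}+O(r^2)<1$, so $\psi(s)>0$.
\end{proof}

\begin{example}\label{ex:1}
Take the cubic Cayley graph of $Q(n,M_0,M_1)$, where $M_0$ and $M_1$ are multiples of $n$ nearest to $\sqrt{\alpha_0T/(n+\log n)}$ and $\sqrt{\alpha_1T/\log n}$. Here $n\to\infty$, and $T=T(n)$ is chosen as follows.
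\end{example}

For fixed $n$ and $T\to\infty$, Proposition \ref{prop:llt} gives $d(sT)\to\tv^1_n(s)$ and $\dsep(sT)\to\sep^1_n(s)$. These are monotone functions of $s$ with continuous limits, so the convergence is uniform on $[1/n,n]$. Choose $T(n)\ge n$ for which both errors are at most $1/n$ on this interval. Lemma \ref{lem:torus} then gives the first row of Theorem \ref{thm:profiles}.

\section{An example with the product condition and no pre-cutoff}\label{sec:lamp}

In this section $n\ge3$ is fixed, and $k\to\infty$ along the integers congruent to $1$ modulo $4$. All statements are for sufficiently large $k$, and implicit constants may depend on $n$ and on other fixed parameters. We take
\begin{equation}\label{eq:param}
\ell:=k^{k^2}\quad\text{or}\quad\ell:=k^{k^3},\qquad\text{and}\qquad T:=3k^2\ell^2.
\end{equation}
In both cases $k=\ell^{o(1)}$. The second value of $\ell$ is used in Example \ref{ex:2} and the first in Example \ref{ex:3}.

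\subsection{The lamp group}
Let $\Lambda:=\{0,\dots,k-1\}^{\Z_4}$. A \emph{line in direction} $w\in\Z_4$ is a set of $k$ points obtained by fixing all coordinates other than the $w$-th. For $0\le p\le k$ define $x_p\in\Lambda$ by
\[
x_p(w):=\#\{0\le j<p\ :\ j\equiv w\bmod4\}.
\]
For $0\le p<k$, let $L_p$ be the line through $x_p$ and $x_{p+1}$. Its direction is $p$ modulo $4$. These lines form a staircase:
\begin{equation}\label{eq:stair}
L_p\cap L_{p+1}=\{x_{p+1}\},\qquad L_p\cap L_{p'}=\emptyset\quad\text{if }p'\ge p+2.
\end{equation}
To check the second claim, take $w\equiv p+1$ if $p'\not\equiv p+1$, and $w\equiv p+2$ otherwise (in which case $p'\ge p+5$). The $w$-th coordinate equals $x_p(w)$ on $L_p$, and equals $x_{p'}(w)>x_p(w)$ on $L_{p'}$.

Let $B_w$ be a copy of the alternating group $\Alt(k)$ acting on the $w$-th coordinate of $\Lambda$, and let $B:=\prod_wB_w$. Let $m:=5k^4$ and $S:=\Alt(m)$. The lamp group is
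\[
H:=S^\Lambda\rtimes B,\qquad(\varphi,\sigma)(\varphi',\sigma')=\big(\varphi\cdot(\varphi'\circ\sigma^{-1}),\sigma\sigma'\big).
\]
The set $D_w:=\Lambda\setminus\bigcup_{p\equiv w}L_p$ is a union of lines in direction $w$, so it is $B_w$-invariant. We define the subgroups
\[
H_w:=\{(\varphi,\sigma)\ :\ \sigma\in B_w,\ \varphi=1\text{ outside }D_w\}\cong S^{D_w}\rtimes B_w.
\]
Since $B$ is transitive on $\Lambda$, the four subgroups generate $H$. For $i\in\Z$, the index in $H_i$, $B_i$ and $D_i$ is read modulo $4$.

An \emph{\textbf{itinerary}} is a sequence of integers $i_1,\dots,i_N$ with $|i_{j+1}-i_j|=1$ for all $j<N$. Its \emph{\textbf{width}} is $\max_ji_j-\min_ji_j$. The next lemma is the heart of the construction.

\begin{lemma}\label{lem:key}
Let $i_1,\dots,i_N$ be an itinerary, let $g_j\in H_{i_j}$ be independent random elements, and write $g:=g_1\cdots g_N=(\varphi,\sigma)$.
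\begin{itemize}
\item[(i)] Suppose that $g_j$ is uniform on $H_{i_j}$ for every $j<N$, and that the width is at most $k-4$. Then
\[
\bbP[\varphi(x)=1\text{ for some }x\in\Lambda]\ge k^{-N}.
\]
\item[(ii)] Suppose that $g_j$ is uniform on $H_{i_j}$ for every $j<N$, with at most one exception. If the width is at least $12$, then
\[
|H|\,\bbP[g=g']\ge1-k^{5k-N}\quad\text{for all }g'\in H.
\]
If the width is at least $k+7$, then $g$ is uniform on $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $g_j=(\varphi_j,\sigma_j)$. For $x\in\Lambda$ consider the trajectory $y_1:=x$, $y_{j+1}:=\sigma_j^{-1}y_j$. Then
\begin{equation}\label{eq:traj}
\varphi(x)=\varphi_1(y_1)\varphi_2(y_2)\cdots\varphi_N(y_N).
\end{equation}
If $g_j$ is uniform then, given $g_1,\dots,g_{j-1}$, the point $y_{j+1}$ is uniform on the line through $y_j$ in direction $i_j$.

(i) Shifting the itinerary by a multiple of $4$, we may assume that $0\le i_j<k$ for all $j$. Take $x\in L_{i_1}$. With probability $k^{-(N-1)}$, for every $j<N$ the point $y_{j+1}$ is the common point of $L_{i_j}$ and $L_{i_{j+1}}$. On this event $y_j\notin D_{i_j}$ for all $j\le N$, and so $\varphi(x)=1$.

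(ii) Choose $j_0<N$ such that $g_j$ is uniform for all $j\in J:=\{1,\dots,N-1\}\setminus\{j_0\}$. We condition on $g_{j_0}$ and $g_N$ throughout. The set $\{i_j:j\in J\}$ is an interval of at least $13$ integers with at most two points removed, so it meets every class modulo $4$. Each of the four independent coordinates of $\sigma$ thus has a uniform factor, and $\sigma$ is uniform on $B$.

Say that $x$ \emph{survives} if $y_j\notin D_{i_j}$ for all $j\in J$. Given $(\sigma_j)_{j\le N}$, the variables $\varphi_j(y)$, with $j\in J$ and $y\in D_{i_j}$, are independent and uniform on $S$. For each $j$ the map $x\mapsto y_j$ is a bijection. So by \eqref{eq:traj} the variables $\varphi(x)$, $x\in\Lambda$, are conditionally independent, and $\varphi(x)$ is uniform unless $x$ survives. It follows that
\begin{equation}\label{eq:surv}
|H|\,\bbP[g=g']\ge1-|B|\,\bbP[\text{some point survives}].
\end{equation}

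Suppose that $x$ survives. For each $j\in J$ there is a unique $p_j\equiv i_j$ with $y_j\in L_{p_j}$, and then also $y_{j+1}\in L_{p_j}$. If $j$ and $j+1$ are both in $J$, then $y_{j+1}\in L_{p_j}\cap L_{p_{j+1}}$. By \eqref{eq:stair} and the congruences,
\begin{equation}\label{eq:offset}
p_{j+1}-p_j=i_{j+1}-i_j.
\end{equation}
Given $y_j$, at most one value of $y_{j+1}$ is therefore compatible with survival. There are at least $N-4$ such indices $j$, so $x$ survives with probability at most $k^{4-N}$. Since $|\Lambda|=k^4$ and $|B|\le k^{4k}$, the first claim follows from \eqref{eq:surv}.

For the second claim we show that survival bounds the width. By \eqref{eq:offset}, $p_j-i_j$ is constant on each side of $j_0$. Suppose that $j_0-1$ and $j_0+1$ both belong to $J$, and let $p:=p_{j_0-1}$ and $p':=p_{j_0+1}$. Pick $w\in\Z_4$ congruent to none of $i_{j_0-1},i_{j_0},i_{j_0+1}$. The points $y_{j_0}\in L_p$ and $y_{j_0+1}\in L_{p'}$ have the same $w$-th coordinate. Thus $x_p(w)=x_{p'}(w)$, which forces $|p-p'|\le3$. The two values of $p_j-i_j$ therefore differ by at most $5$. In all cases $|i_j-i_{j'}|\le k+4$ for $j,j'\in J$, and the width is at most $k+6$. If the width is larger, no point survives, and \eqref{eq:surv} shows that $g$ is uniform.
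\end{proof}

We need a bounded number of efficient generators for each subgroup.

\begin{lemma}\label{lem:gen}
Each $H_w$ contains five elements $\gamma$, each a product of two involutions of $H_w$, such that the set $\Sigma_w$ formed by $1$ and the ten elements $\gamma^{\pm2}$ generates $H_w$ with diameter $k^{O(1)}$.
\end{lemma}

\begin{proof}
Let $j\ge5$ with $j\equiv1\bmod4$. The cycles $(1\,2\,3)$ and $(1\,2\cdots j)$ generate $\Alt(j)$ with diameter $O(j^3)$, since an even permutation is a product of $O(j^2)$ cycles on three consecutive points. Each of the two is a product of two even involutions. The first equals $(1\,2)(4\,5)\cdot(2\,3)(4\,5)$. The second is a product of two reflections of the $j$-gon, each made of $(j-1)/2$ transpositions.

Take these two generators of $B_w$. Take also the two functions which are constant on $D_w$, with values the two generators of $S$. For the fifth element, split $\{1,\dots,m\}$ into sets $I_x$, $x\in\Lambda$, of five points each, and let $\eta(x)$ be a $3$-cycle inside $I_x$ for every $x\in D_w$. All five elements are products of two involutions of $H_w$. They have odd order at most $m$, so each is a power of its square with exponent at most $m$. It is thus enough to bound word lengths in the five elements themselves.

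Elements of $B_w$ and constant functions have length $O(m^3)$. Given $x\in D_w$, take a constant function whose value is a $3$-cycle inside $I_x$ sharing exactly one point with $\eta(x)$. Its commutator with $\eta$ is a $3$-cycle at $x$ and is trivial elsewhere. Conjugating by constants gives every $3$-cycle at $x$. Every element of $S^{D_w}$ is a product of at most $k^4m$ of these.
\end{proof}

\subsection{The group and its two generators}
Let $Q=Q(n,M_0,M_1)$ with $M_0$ divisible by $4\ell$, so that $\theta$ is defined on $Q$ modulo $4\ell$. Set
\[
G:=H^{\Z_{4\ell}}\rtimes Q,\qquad(f,q)(f',q')=\big(f\cdot f'(\cdot-\theta(q)),\,qq'\big).
\]
List the twenty elements given by Lemma \ref{lem:gen} as $\gamma_r=\iota_r\iota'_r$, $1\le r\le20$, where $\iota_r,\iota_r'$ are involutions of $H_{w(r)}$. Define $\beta:\Z_{4\ell}\to H$ by
\[
\beta\big(w(r)\ell+2^{2r-1}n\big):=\iota_r,\qquad\beta\big(w(r)\ell+2^{2r}n\big):=\iota_r',
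\]
and $\beta:=1$ at all other sites. Our generators are
\[
a:=(1,a_0),\qquad b:=(\beta,b_0).
\]
The element $a$ has order at least $3$, and $b$ is an involution because $\theta(b_0)=0$.

If $n$ divides $p$, then $a_0^p$ is central and $a^{-p}ba^p=(\beta(\cdot+p),b_0)$. For $p=2^{2r-1}n$ and $p'=2^{2r}n$, consider the word
\[
V_r:=\big(a^{-p}\,b\,a^{p}\,a^{-p'}\,b\,a^{p'}\big)^2.
\]
Its value in $G$ is $(f,1)$, where $f(u)=(\beta(u+p)\beta(u+p'))^2$. Now $f(u)=1$ unless $u+p$ and $u+p'$ both lie in the support of $\beta$. Nonzero differences of powers of $2$ are all distinct, and $\ell$ is large, so this happens only for $u=w(r)\ell$. Thus $V_r$ equals $\gamma_r^2$ at the site $w(r)\ell$ and is trivial elsewhere. The word $V_r'$ obtained by exchanging $p$ and $p'$ gives $\gamma_r^{-2}$ at the same site.

Conjugation by powers of $a$ moves these elements to any site. Hence $\langle a,b\rangle$ contains $H^{\Z_{4\ell}}$, and so equals $G$. We have obtained a cubic Cayley graph of $G$.

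\subsection{Decomposing the walk}
We realize the lazy simple random walk $X_t=(f_t,Y_t)$ on $G$ as a product of independent \emph{letters}. These are uniform on an alphabet of six symbols: $a$, $a^{-1}$, $b$, and three symbols $1,1',1''$ which stand for the identity. Then $(Y_t)$ is the walk on $Q$ from \S\ref{sec:pre}. Let $\theta_t\in\Z$ be the number of letters $a$ minus the number of letters $a^{-1}$ up to time $t$. This is a symmetric walk with steps in $\{-1,0,1\}$ and variance $1/3$ per step, and
\begin{equation}\label{eq:lamp}
f_t(u)=\prod_{j\le t\,:\ \text{letter $j$ is }b}\beta(u-\theta_j),
\end{equation}
where the factors are taken in increasing order of $j$.

One letter $b$ changes forty lamps at once. To obtain independence between lamps, we reveal most of the letters. Let $K$ be the length of the unreduced word $V_1V_1'\cdots V_{20}V_{20}'$, which depends only on $n$. Let $\omega=(\omega_w)\in\prod_w\Sigma_w$. In this word, keep unchanged the at most four factors which produce the nontrivial $\omega_w$, and replace every $b$ by $1$ in the other factors. Call the result $V[\omega]$. These $11^4$ words are distinct, and they all have their letters $a^{\pm1}$ in the same places. The value of $V[\omega]$ is $(f,1)$, where $f(w\ell)=\omega_w$ for $w\in\Z_4$, and $f=1$ elsewhere.

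Cut the sequence of letters into consecutive \emph{blocks} of length $K$. The block which begins at time $jK$ is said to be \emph{based at} $\theta_{jK}$. A block is \emph{\textbf{special}} if it is one of the words $V[\omega]$. From now on $t$ is a multiple of $K$. Let $\cF_t$ be the $\sigma$-field which records which of the first $t/K$ blocks are special, together with the letters of those that are not. Then $(\theta_j)_{j\le t}$ and $Y_t$ are $\cF_t$-measurable. Given $\cF_t$, the labels $\omega_w$ of all the special blocks are independent and uniform on the respective sets $\Sigma_w$. A special block based at $z$ multiplies the lamp at $z+w\ell$ by $\omega_w$, for each $w$, and does nothing else.

Let $R:=2^{40}n$. For an integer $u$, the \emph{zones} of $u$ are the intervals $Z_i(u)$, $i\in\Z$, of radius $R$ and center $u-i\ell$. If $z\in Z_i(u)$ then $\beta(u-z)\in H_i$, and if $z$ is in no zone of $u$ then $\beta(u-z)=1$. Let $\tau_1$ be the first time at which $\theta$ is in a zone of $u$. Let $i_j$ be the index of the zone containing $\theta_{\tau_j}$, and let $\tau_{j+1}$ be the first later time at which $\theta$ is in another zone of $u$. We call $[\tau_j,\tau_{j+1})$ the $j$-th \emph{\textbf{visit}} of $u$. It is \emph{long} if at least $\ell^{1/3}$ special blocks based at the center of $Z_{i_j}(u)$ begin during it, and \emph{short} otherwise.

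Let $N_u:=\#\{j:\tau_j\le t\}$. The visits $j<N_u$ are called \emph{completed}, and $i_1,\dots,i_{N_u}$ is the itinerary of $u$. Put $\cR_t:=\max_{j\le t}\theta_j-\min_{j\le t}\theta_j$. Counting the zones met by the path gives, whenever $N_u\ge1$,
\begin{equation}\label{eq:width}
\cR_t/\ell-2\ \le\ \text{width of the itinerary of }u\ \le\ \cR_t/\ell+1.
\end{equation}
So all the lamps have nearly the same width. By Donsker's theorem, for $t\sim sT$ and any constant $C$,
\begin{equation}\label{eq:donsker}
\bbP[\cR_t\le(k+C)\ell]\to\rho(s),\qquad\bbP[\cR_t\le C\ell]\to0.
\end{equation}
We identify $\Z_{4\ell}$ with $\{0,\dots,4\ell-1\}$. The following estimate is proved in \S\ref{app:visits}.

\begin{lemma}\label{lem:visits}
Fix $s>0$ and $\delta\in(0,1)$, and let $t\sim sT$. The event $\cG\in\cF_t$ that both of the following hold has probability tending to $1$.
\begin{itemize}
\item[(a)] Every $u\in\Z_{4\ell}$ has $N_u\ge(1-\delta)sk^2$ and at most one short completed visit.
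\item[(b)] At least $2\ell$ sites $u$ have $N_u\le(1+\delta)sk^2$ and no short completed visit.
\end{itemize}
\end{lemma}

\subsection{The law of the lamps}

\begin{proposition}\label{prop:lamps}
Fix $s>0$, and let $t\sim sT$ be a multiple of $K$.
\begin{itemize}
\item[(i)] If $\ell=k^{k^3}$, or if $s<1$, then $d(t)\ge\rho(s)-o(1)$.
\item[(ii)] There is an event $E\in\cF_t$ with $\bbP[E^c]\le\rho(s)+o(1)$ such that, uniformly in $t'\ge0$ and $(f,q)\in G$,
\begin{equation}\label{eq:minor}
|G|\,\bbP[X_{t+t'}=(f,q)]\ge(1-o(1))\,|Q|\,\bbP[E,\ Y_{t+t'}=q].
\end{equation}
If $\ell=k^{k^2}$ and $s>1$, then $E$ can be chosen with $\bbP[E^c]=o(1)$.
\item[(iii)] Given $\cF_t$, the lamps $f_t(u)$ are independent. With probability $1-o(1)$,
\[
\min_{u\in\Z_{4\ell},\,g\in H}|H|\,\bbP[f_t(u)=g\mid\cF_t]\ge1-o(1).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Grouping the factors of \eqref{eq:lamp} by visits gives
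\[
f_t(u)=g_1(u)\cdots g_{N_u}(u),\qquad g_j(u)\in H_{i_j}.
\]
Since $\ell>2R+2K$, the path of $\theta$ during one block meets at most one zone of $u$. The whole contribution of a block to the lamp at $u$ therefore goes into a single $g_j(u)$. Hence, given $\cF_t$, the element $g_j(u)$ is a product of deterministic elements of $H_{i_j}$ and of uniform elements of $\Sigma_{i_j}$. There is one of the latter for each special block which is based at the center of $Z_{i_j}(u)$ and begins during that visit, before time $t$. Different pairs $(u,j)$ use different labels. So all the $g_j(u)$ are conditionally independent, which gives the first claim in (iii).

By Lemmas \ref{lem:diam} and \ref{lem:gen}, and because $\log|H|=k^{O(1)}=\ell^{o(1)}$, the conditional law of $g_j(u)$ for a long completed visit is at least $1-\ell^{-5}$ times the uniform law on $H_{i_j}$. Define $\tilde f$ like $f_t$, but with each of these factors replaced by an independent uniform element of $H_{i_j}$. There are at most $4\ell(t+1)\le\ell^4$ factors, so
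\begin{equation}\label{eq:ideal}
\bbP[f_t=f\mid\cF_t]\ge(1-\ell^{-1})\,\bbP[\tilde f=f\mid\cF_t]\quad\text{for all }f.
\end{equation}
Given $\cF_t$, the $\tilde f(u)$ are independent, and we can apply Lemma \ref{lem:key} to each of them.

(i) Under either assumption we can fix $\delta$ such that $\ell k^{-(1+\delta)sk^2}\to\infty$. Let $\mathcal A$ be the set of configurations in which some lamp $(\varphi,\sigma)$ has $\varphi(x)=1$ for some $x\in\Lambda$. Its uniform measure is at most $4\ell k^4/|S|$. This tends to $0$, since $|S|\ge2^{5k^4-2}$. On the event $\cG\cap\{\cR_t\le(k-5)\ell\}$, property (b), \eqref{eq:width} and Lemma \ref{lem:key}(i) give
\[
\bbP[\tilde f\notin\mathcal A\mid\cF_t]\le\big(1-k^{-(1+\delta)sk^2}\big)^{2\ell}\to0.
\]
By \eqref{eq:ideal} and \eqref{eq:donsker}, $\bbP[f_t\in\mathcal A]\ge\rho(s)-o(1)$.

(ii) Let $E:=\cG\cap\{\cR_t\ge(k+9)\ell\}$, with $\delta=1/2$. Then $\bbP[E^c]\to\rho(s)$. On $E$, property (a), \eqref{eq:width} and Lemma \ref{lem:key}(ii) show that $\tilde f$ is conditionally uniform. If $\ell=k^{k^2}$ and $s>1$, fix instead $\delta$ with $(1-\delta)s>1$, and let $E:=\cG\cap\{\cR_t\ge14\ell\}$. Then $\bbP[E^c]\to0$. On $E$, the same lemma bounds the conditional law of $\tilde f$ from below by the uniform law times
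\[
\big(1-k^{5k-(1-\delta)sk^2}\big)^{4\ell}=1-o(1).
\]
In both cases \eqref{eq:ideal} gives $\bbP[f_t=f\mid\cF_t]\ge(1-o(1))|H|^{-4\ell}$ on $E$. Now condition on $\cF_t$ and on all the letters after time $t$. This determines $Y_{t+t'}$, and $f_{t+t'}$ is then $f_t$ multiplied by a known configuration. So $f_{t+t'}$ obeys the same lower bound, and \eqref{eq:minor} follows.

(iii) Take $\delta=1/2$. On $\cG\cap\{\cR_t\ge14\ell\}$, by \eqref{eq:ideal} and Lemma \ref{lem:key}(ii), the minimum in question is at least $(1-\ell^{-1})(1-k^{5k-sk^2/2})$.
\end{proof}

\subsection{The example}

\begin{example}\label{ex:2}
Take the cubic Cayley graph of $G$ with $n=3$, $\ell=k^{k^3}$ and $M_0=M_1=12\ell$, and let $k\to\infty$.
\end{example}

Proposition \ref{prop:lamps}(i) and monotonicity give $\liminf d(sT)\ge\rho(s)$. For the upper bound fix $s'<s$. Let $t\sim s'T$ be a multiple of $K$, and let $t':=\lfloor sT\rfloor-t$. Since $T/M_0^2\to\infty$, the Markov property and Proposition \ref{prop:llt}(ii) yield
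\[
|Q|\,\bbP[E,\ Y_{t+t'}=q]\ge\bbP[E]\big(1-\dsep^Q(t')\big)\ge1-\rho(s')-o(1).
\]
By \eqref{eq:minor}, $\limsup\dsep(sT)\le\rho(s')$. Letting $s'\uparrow s$ proves the second row of Theorem \ref{thm:profiles}.

It remains to bound the relaxation time. Let $t\sim T$ be a multiple of $K$. It suffices to show that $\lambda_2^t\to0$, as this forces $T(1-\lambda_2)\to\infty$. Let $F$ be an eigenfunction for $\lambda_2$, and let $\Pi_u$ be the operator which averages a function over the value of the lamp at $u$. This operator is an average of left translations, so it commutes with $P$.

If $\Pi_uF=F$ for all $u$, then $F$ is a non-constant eigenfunction of the walk on $Q$, and $\lambda_2^t\le2d^Q(t)\to0$. Otherwise, replacing $F$ by $F-\Pi_uF$ for a suitable $u$, we may assume that $\Pi_uF=0$. Let $g=(f,q)$ maximize $|F|$. The lamp at $u$ of $gX_t$ is $f(u)f_t(u-\theta(q))$. By Proposition \ref{prop:lamps}(iii), given $\cF_t$ this lamp is independent of all the other coordinates of $gX_t$, and with probability $1-o(1)$ its conditional law is within $o(1)$ of uniform in total-variation. Therefore
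\[
\lambda_2^t\,|F(g)|=|\bbE F(gX_t)|\le|\bbE\,\Pi_uF(gX_t)|+o(1)|F(g)|=o(1)|F(g)|.
\]
This proves that $\rel=o(T)$.

\section{An example with separation cutoff and no total-variation cutoff}\label{sec:ex3}

We now use the smaller value of $\ell$, so that the lamps are mixed just after time $T$. We also enlarge $Q$, so that its separation cutoff occurs at that time.

\begin{example}\label{ex:3}
Take the cubic Cayley graph of $G$ with $\ell=k^{k^2}$, where $M_j$ is a multiple of $4n\ell$ nearest to $\sqrt{\alpha_jT/\log n}$ for $j=0,1$. Here $n\to\infty$, and $k=k(n)$ is chosen below.
\end{example}

First fix $n$ and let $k\to\infty$. Since $\sqrt T/\ell\to\infty$, we have $\alpha_jT/M_j^2\to\log n$, and Proposition \ref{prop:llt}(i) applies with $\kappa=0$. Neither distance increases under the projection from $G$ to $Q$. Hence, for all $s>0$,
\begin{equation}\label{eq:A}
\liminf_{k}d(sT)\ge\tv^0_n(s),\qquad\liminf_{k}\dsep(sT)\ge\sep^0_n(s).
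\end{equation}

Next, write $\bbP[E,Y_t=q]=\bbP[Y_t=q]-\bbP[E^c,Y_t=q]$ in \eqref{eq:minor} with $t'=0$. Summing over $G$ gives $d(t)\le d^Q(t)+\bbP[E^c]+o(1)$. Together with Proposition \ref{prop:lamps}(i) and monotonicity, this shows that for $s<1$,
\begin{equation}\label{eq:B}
\rho(s)\le\liminf_kd(sT)\le\limsup_kd(sT)\le\rho(s)+\tv^0_n(s).
\end{equation}

Finally let $s>1$ and fix $s'\in(1,s)$. Let $t\sim s'T$ be a multiple of $K$, let $t':=\lfloor sT\rfloor-t$, and choose $E$ with $\bbP[E^c]\to0$. By the Markov property and the last assertion of Proposition \ref{prop:llt}(i),
\[
|Q|\,\bbP[E^c,\ Y_{t+t'}=q]\le\bbP[E^c]\cdot|Q|\max_{q'}\bbP[Y_{t'}=q']\to0.
\]
So the right-hand side of \eqref{eq:minor} is at least $1-\dsep^Q(sT)-o(1)$, uniformly in $q$. Thus, for $s>1$,
\begin{equation}\label{eq:C}
\limsup_k\dsep(sT)\le\sep^0_n(s).
\end{equation}

Enumerate the positive rationals. Choose $k(n)\ge n$ so large that, for the first $n$ of them, the applicable bounds among \eqref{eq:A}--\eqref{eq:C} hold at $k=k(n)$ with error at most $1/n$. Lemma \ref{lem:torus} and the inequality $d\le\dsep$ then give the third row of Theorem \ref{thm:profiles} for rational $s$. It extends to the other values of $s$ by monotonicity and the continuity of $\rho$. This completes the proof of Theorems \ref{thm:profiles} and \ref{thm:main}.

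\appendix
\section{Proofs of the technical results}

\subsection{Proof of Proposition \ref{prop:llt}}\label{app:llt}
For $\xi\in\R^n$ define a unitary representation of $\Gamma$ on $\C^{\Sym(n)}$ by
\[
\big(U_\xi(y,\tau)v\big)(\sigma):=e^{i\xi\cdot\sigma y}\,v(\sigma\tau).
\]
Set $F_\xi:=\frac12I+\frac16\big(U_\xi(a_0)+U_\xi(a_0^{-1})+U_\xi(b_0)\big)$. This matrix is Hermitian, and $0\le F_\xi\le I$. If $(y_t,\sigma_t)$ is the lazy walk on $\Gamma$, then $F_\xi^t(\id,\sigma)=\bbE[e^{i\xi\cdot y_t};\,\sigma_t=\sigma]$. The characters of $\Z^n/A\Z^n$ correspond to the points $\xi_z:=2\pi A^{-1}z$, $z\in\Z^n$, taken modulo $2\pi\Z^n$. Fourier inversion gives
\begin{equation}\label{eq:fourier}
|Q|\,\bbP[Y_t=(y,\sigma)]=\sum_{z\,:\ \xi_z\in[-\pi,\pi)^n}e^{-i\xi_z\cdot y}\ n!\,F^t_{\xi_z}(\id,\sigma).
\end{equation}

Each translation $(e_j,\id)$ is a fixed word in $a_0^{\pm1},b_0$. So there is $C=C(n)$ such that every unit vector $v$ satisfies
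\[
\sum_{j=1}^n|e^{i\xi\cdot e_j}-1|^2=\sum_{j=1}^n\|U_\xi(e_j,\id)v-v\|^2\le C\,\langle(I-F_\xi)v,v\rangle.
\]
Consequently, for some $c=c(n)>0$,
\begin{equation}\label{eq:norm}
\|F_\xi\|\le1-c|\xi|^2\quad\text{for all }\xi\in[-\pi,\pi]^n.
\end{equation}

The matrix $F_0$ drives an irreducible lazy walk on $\Sym(n)$, so its top eigenvalue $1$ is simple. For $\xi$ near $0$, the top eigenvalue $\lambda(\xi)$ of $F_\xi$ and its eigenprojection are therefore smooth in $\xi$, and the other eigenvalues stay bounded away from $1$. At $\xi=0$ all entries of the eigenprojection equal $1/n!$. By \eqref{eq:norm}, $\lambda(\xi)=1-\mathsf q(\xi)+O(|\xi|^3)$ for a positive definite quadratic form $\mathsf q$.

Permuting the coordinates of $\xi$ conjugates $F_\xi$ by a left translation of $\Sym(n)$, so $\mathsf q$ is invariant under permutations. Hence there are $\alpha_0,\alpha_1>0$ with
\[
4\pi^2\mathsf q(\xi)=\alpha_0|\xi^\parallel|^2+\alpha_1|\xi^\perp|^2,
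\]
where $\xi^\parallel$ and $\xi^\perp$ are the components of $\xi$ along $\one$ and $\one^\perp$. Note that $(z\cdot\one)^2=n|z^\parallel|^2$. In case (i), for each fixed $z$,
\[
t\,\mathsf q(\xi_z)=\frac{\alpha_0t}{M_0^2}|z^\parallel|^2+\frac{\alpha_1t}{M_1^2}|z^\perp|^2\ \to\ s|z|^2\log n+\kappa s(z\cdot\one)^2.
\]
Thus $n!\,F^t_{\xi_z}(\id,\sigma)$ converges to the $z$-th Fourier coefficient in \eqref{eq:h}. By \eqref{eq:norm}, the terms of \eqref{eq:fourier} are bounded by $n!\,e^{-c'|z|^2}$ for some $c'>0$. Dominated convergence now gives
\[
\max_{(y,\sigma)\in Q}\Big|\,|Q|\,\bbP[Y_t=(y,\sigma)]-h^\kappa_{n,s}(2\pi A^{-1}y)\Big|\to0.
\]
Since $A^{-1}\to0$, the points $2\pi A^{-1}y$ become dense and equidistributed in the torus. As $h^\kappa_{n,s}$ is continuous, all three assertions of (i) follow. In case (ii) the same domination holds. The term $z=0$ tends to $1$, and every other term tends to $0$ by \eqref{eq:norm}. \qed

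\subsection{Proof of Lemma \ref{lem:visits}}\label{app:visits}
In this proof, stopping times and conditioning refer to the filtration generated by the letters.

\medskip
\emph{Step 1: the number of visits of one site.}
For $j\ge2$, the point $\theta_{\tau_j}$ is an endpoint of a zone. It lies at distance $\ell-2R$ from one neighboring zone and at distance $\ell$ from the other. By symmetry the durations $\tau_{j+1}-\tau_j$, $j\ge2$, are i.i.d. They have mean $3\ell(\ell-2R)$ and variance $O(\ell^4)$. Also $\bbE\tau_2=O(\ell^2)$. Chebyshev's inequality gives
\begin{equation}\label{eq:lln}
N_u/(sk^2)\to1\quad\text{in probability, uniformly in }u.
\end{equation}
By Kolmogorov's maximal inequality, each of these durations exceeds $\ell^2$ with probability at least $1/2$. As $t/\ell^2=O(k^2)=\ell^{o(1)}$, a binomial tail bound gives $\bbP[N_u>\ell^{1/10}]\le\exp(-c\ell^{1/10})$. Hence
\begin{equation}\label{eq:maxN}
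\bbP\big[N_u\le\ell^{1/10}\text{ for all }u\in\Z_{4\ell}\big]\to1.
\end{equation}

\medskip
\emph{Step 2: a lower bound for all sites at once.}
Let $\eps:=\delta/10$ and fix an integer $v$. Call a visit of $v$ \emph{wide} if, during it, $\theta$ hits both points at distance $\lfloor\eps\ell\rfloor$ from the center of the zone. For $j\ge2$ these events are i.i.d. By the gambler's ruin formula, they have probability at least $1-3\eps$. Put $J:=\lfloor(1-\eps)sk^2\rfloor$. By \eqref{eq:lln} and the law of large numbers, with probability tending to $1$ we have $N_v\ge J$, and at most $4\eps J$ of the visits $2,\dots,J-1$ fail to be wide. In that case there are at least $J-3-8\eps J\ge(1-\delta)sk^2$ indices $j$ such that the visits $j$ and $j+1$ of $v$ are both wide and completed.

Let $|u-v|\le\eps\ell$. During a wide visit of $v$ to $Z_i(v)$, the walk passes through the center of $Z_i(u)$. Mark the first time at which it does so. Between the marked times of two consecutive wide visits of $v$, a new visit of $u$ begins. So $N_u\ge(1-\delta)sk^2$ for all such $u$ simultaneously. A union bound over $O(1/\eps)$ values of $v$ proves the first half of (a).

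\medskip
\emph{Step 3: short visits.}
We claim that, given the letters up to time $\tau_j$, the $j$-th visit of $u$ is short with probability $O(\ell^{-2/3})$. Put $Z:=Z_{i_j}(u)$, $K':=R+2K$ and $c_0:=6^{-K'}$. Let $\zeta_0:=\tau_j$, and let $\zeta_{r+1}$ be the first time from $\zeta_r+K'$ on at which $\theta\in Z$.

Given the past at time $\zeta_r$, with probability at least $c_0$ the next $K'$ letters contain a special block based at the center of $Z$. Indeed, the walk may go straight to the center, hold until a block begins, and then spell a special word. On the other hand, by gambler's ruin, the conditional probability that $\theta$ enters another zone of $u$ during $[\zeta_r,\zeta_{r+1}]$ is at most $K'/(\ell-2R)$. With $J':=\lceil2\ell^{1/3}/c_0\rceil$, the probability of a short visit is thus at most
\[
\frac{J'K'}{\ell-2R}+\bbP\big[\mathrm{Bin}(J',c_0)<\ell^{1/3}\big]=O(\ell^{-2/3}).
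\]

A block based at the center of $Z$ which begins during the visit ends before $\tau_{j+1}$. So whether the visit is short is known at time $\tau_{j+1}$, and the claim can be applied to two visits in succession. The probability that two of the first $\ell^{1/10}$ visits of $u$ are short is therefore $O(\ell^{1/5-4/3})=o(1/\ell)$. A union bound over $u$, together with \eqref{eq:maxN}, proves the second half of (a).

Lastly, by \eqref{eq:lln} and the claim, a given site fails the conditions in (b) with probability $o(1)+O(k^2\ell^{-2/3})=o(1)$, uniformly over the sites. Markov's inequality, applied to the number of failing sites, proves (b). \qed

\end{document}
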